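\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hb}{\widehat\beta}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\1}{\mathsf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[A nonlinear Feynman--Kac formula]
{Brownian intersection local times:\\
A nonlinear Feynman--Kac formula and the Yamabe equation}
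\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We weight a large Poisson family of Brownian motions in $\R^d$ by a negative
exponential of their $p$-fold intersection local time in a set $U$. For all
$p(d-2)\le d$ and every coupling $\kappa>0$ this yields a Feynman--Kac formula
for $\frac12\Delta\psi=\kappa\1_U\psi^{2p-1}$, the exponential rate of the
total weight, and a law of large numbers for the paths. In the two critical
cases, double points in $\R^4$ and triple points in $\R^3$, the coupling is
renormalised by an explicit logarithm, and the weight may be replaced by
conditioning on non-intersection. The conditioned paths become, up to time
change, Brownian motions of a conformal metric of constant negative scalar
curvature in $U$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Let $W$ be a Brownian motion run until its exit time $T$ from a domain
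$B\subset\R^d$ with Green function $G$. For a bounded, compactly supported
potential $V\ge0$, the Feynman--Kac formula says that
\begin{equation}\label{FK}
u_V(x)=E_x\Big[\exp\Big(-\int_0^TV(W_s)\,ds\Big)\Big]
\quad\text{solves}\quad u_V(x)=1-\int G(x,y)V(y)u_V(y)\,dy .
\end{equation}
Thus occupation times are tied to linear equations.

K\"onig and M\"orters \cite{KM06} proposed that intersection local times are
tied in a similar way to nonlinear equations. They proved that the intersection
local time of $p$ paths, conditioned to be large, takes its shape from a
nonlinear eigenvalue problem with power $2p-1$. They also named two tools whose
analogues were missing: the Donsker--Varadhan theory and the Feynman--Kac
formula. The first has since been developed, see \cite{Ch10,KM13,Pa26}. This
paper is about the second.

Since intersection local time has no positive exponential moments, the exponent
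must have the sign it has in \eqref{FK}. We let the number of paths tend to
infinity and replace the occupation time in \eqref{FK} by the sum of the
intersection local times of all $p$-tuples. The effect of adding one more path,
started at $x$, then solves a nonlinear equation in $x$.

Our main point is that this remains true in the \emph{critical} cases
$p(d-2)=d$, which lie outside the setting of \cite{KM06}. There $p$ paths just
fail to meet, and one has to thicken them. The exponent $2p-1$ becomes the
conformally invariant exponent $\frac{d+2}{d-2}$, and merely forbidding
intersections produces the Yamabe equation with negative curvature, studied by
Loewner and Nirenberg \cite{LN74}. For example, Brownian interlacements of the
right intensity in $\R^4$, conditioned not to touch each other in a ball, move
in that ball like time-changed hyperbolic Brownian motions.

\subsection{Intersection local times of a cloud of paths}
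Fix integers $d\ge1$ and $p\ge2$ with $p(d-2)\le d$. There are two regimes.
\begin{itemize}
\item \emph{Subcritical:} $d\le2$ and $p$ is arbitrary, or $(d,p)=(3,2)$.
\item \emph{Critical:} $(d,p)=(4,2)$ or $(d,p)=(3,3)$.
\end{itemize}
Let $B$ be a bounded domain; for $d\ge3$ we also admit $B=\R^d$. Let $P_x$ be
the law of Brownian motion started at $x$ and killed on leaving $B$. Write
$L=L^w$ for the occupation measure of a path $w$, and
$\A f(x)=\int G(x,y)f(y)\,dy$, with the same notation for measures. As in
\cite{KM06}, $\D(B)=H_0^1(B)$ for bounded $B$, and $\D(\R^d)$ consists of the
functions vanishing at infinity with gradient in $L^2$.

Let $U$ be a nonempty bounded open set with Lipschitz boundary and
$\overline U\subset B$, and let $K\subset B$ be a compact neighbourhood of
$\overline U$. Let $\mu$ be the equilibrium measure of a compact subset of $B$
containing $K$ in its interior. So $\mu$ is finite, its support is disjoint from
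$K$, and $\A\mu\le1$ with equality on $K$. Put $\n=\int\mu(dx)P_x$.

The \emph{cloud} $\omega$ is a Poisson process of paths with intensity $N\n$,
with law $\P$ and expectation $\E$. For $B=\R^d$, its trace on $K$ is that of
Brownian interlacements at level $N$, see \cite{Sz13}. Under $\E_x$ the cloud
contains one additional independent path with law $P_x$.

Let $\varphi_\eps$ be the uniform probability density on the open ball
$B(0,\eps)$, let $L^w_\eps=L^w*\varphi_\eps$, and define
\[
\ell_\eps(w_1,\dots,w_p)=\int_U\prod_{i=1}^pL_\eps^{w_i}(y)\,dy,\qquad
\cL(\omega)=\sum_{\{w_1,\dots,w_p\}\subset\omega}\ell_\eps(w_1,\dots,w_p).
\]
The sum runs over sets of $p$ distinct paths. Note that $\cL=0$ if and only if
no point of $U$ lies in the open $\eps$-sausages of $p$ distinct paths.

In the subcritical cases $\ell_\eps$ converges in $L^2$, as $\eps\downarrow0$,
to the intersection local time $\ell_0$ of the paths in $U$, see
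\cite{Ch10,KM06}. There we allow $\eps=0$. In the critical cases we instead
allow the parameter $\beta$ below to be infinite, reading $e^{-\beta\cL}$ as
$\1_{\{\cL=0\}}$.

\subsection{The main result}
Define
\[
\lambda=\begin{cases}0&\text{in the subcritical cases,}\\
(p-1)\,\pi^{-2}\log(1/\eps)&\text{in the critical cases.}\end{cases}
\]
Throughout, $N\to\infty$, and $\eps=\eps_N\to0$ and $\beta=\beta_N>0$ satisfy
\begin{equation}\label{scaling}
\kappa_N:=\frac{N^{p-1}}{(p-1)!}\,\hb\longrightarrow\kappa\in(0,\infty),
\qquad\text{where}\qquad \frac1{\hb}=\frac1\beta+\lambda .
\end{equation}

\begin{theorem}[Feynman--Kac formula]\label{main}
The equation
\begin{equation}\label{eq}
\psi(x)=1-\kappa\int_UG(x,y)\,\psi(y)^{2p-1}\,dy,\qquad x\in B,
\end{equation}
has exactly one nonnegative solution, and for every $x\in B$,
\begin{equation}\label{NFK}
\psi(x)=\lim_{N\to\infty}\frac{\E_x[e^{-\beta\cL}]}{\E[e^{-\beta\cL}]} .
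\end{equation}
Moreover,
\begin{equation}\label{rate}
\lim_{N\to\infty}\frac1N\log\E[e^{-\beta\cL}]
=-\min\Big\{\frac12\|\nabla v\|_2^2+\frac\kappa p\int_Uv^{2p}\,:\,
1-v\in\D(B)\Big\},
\end{equation}
and $\psi$ is the unique minimiser.
\end{theorem}

The solution also describes the paths. Let $\hP$ be the probability measure with
density proportional to $e^{-\beta\cL}$ with respect to $\P$, and put
\[
V_*=\kappa\1_U\psi^{2p-2},\qquad
P_x^\psi=\psi(x)^{-1}e^{-\la V_*,L\ra}\,P_x .
\]
By Girsanov's theorem, $P^\psi_x$ is the law of the diffusion with generator
$\frac12\Delta+\nabla\log\psi\cdot\nabla$, killed on leaving $B$.

\begin{theorem}[Law of large numbers]\label{LLN}
For every bounded measurable function $F$ on path space,
\[
\frac1N\sum_{w\in\omega}F(w)\longrightarrow\int\mu(dx)\,\psi(x)\,E_x^\psi[F]
\qquad\text{in $\hP$-probability.}
\]
\end{theorem}

In the critical cases with $\beta=\infty$, the measure $\hP$ is the law of the
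cloud conditioned on $\{\cL=0\}$. Condition \eqref{scaling} then reads
\[
N\sim\frac{\kappa}{\pi^2}\log\frac1\eps\quad(d=4),\qquad\qquad
N\sim\frac2\pi\sqrt{\kappa\log\frac1\eps}\quad(d=3).
\]
By \eqref{NFK}, $\psi(x)$ is the limiting probability that a new motion from
$x$ can be added to the conditioned cloud without violating the constraint.

\begin{cor}[Non-intersection and curvature]\label{geo}
Consider a critical case with $\beta=\infty$.
\begin{enumerate}
\item[(i)] The metric $g=\psi^{4/(d-2)}|dx|^2$ has constant scalar curvature
$-8\kappa\frac{d-1}{d-2}$ in $U$. The limit law $P^\psi_x$ of the conditioned
paths is that of a time-changed Brownian motion of $g$.
\item[(ii)] If $B=\R^d$ and $U$ is the unit ball, then $g$ is hyperbolic in $U$.
If moreover $d=4$ and $s\in(0,1)$ is defined by $\kappa=4s/(1-s)^4$, then
\[
\P\{\text{the $\eps$-sausages are pairwise disjoint in }U\}
=\eps^{\,\kappa s(3+4s-s^2)/3+o(1)} .
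\]
\item[(iii)] Let $U$ be smooth, with $U$ and $B\setminus\overline U$ connected.
As $\kappa\uparrow\infty$, the metric $\kappa g$ increases in $U$ to the
Loewner--Nirenberg metric $\Psi^{4/(d-2)}|dx|^2$. Here $\Psi$ is the positive
solution of $\frac12\Delta\Psi=\Psi^{2p-1}$ in $U$ which blows up at
$\partial U$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Use $\frac12\Delta\psi=\kappa\psi^{(d+2)/(d-2)}$ in $U$ and the formulas
\[
R_g=-\tfrac{4(d-1)}{d-2}\,\psi^{-\frac{d+2}{d-2}}\Delta\psi,\qquad
\Delta_g=\psi^{-\frac4{d-2}}\big(\Delta+2\nabla\log\psi\cdot\nabla\big).
\]

(ii) Choose $s\in(0,1)$ with $2\kappa=d(d-2)s(1-s)^{-2p}$. The function
\[
\psi(x)=\begin{cases}(1-s)^{d/2}(1-s|x|^2)^{1-d/2},&|x|\le1,\\
1-s|x|^{2-d},&|x|\ge1,\end{cases}
\]
is $C^1$ and solves \eqref{eq}. So $g$ is, in $U$, a multiple of the Poincar\'e
metric of $B(0,s^{-1/2})$. For $d=4$ the minimum in \eqref{rate} is
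\[
\kappa\int_U\psi^3-\frac\kappa2\int_U\psi^4
=2\pi^2s-\frac{\pi^2}3s(1-s)(3-s)=\frac{\pi^2}3s(3+4s-s^2).
\]

(iii) With $M=\kappa^{1/(2p-2)}$, the function $\Psi_M=M\psi$ solves
$\Psi_M=M-\A(\1_U\Psi_M^{2p-1})$. By comparison it increases with $M$. It is
locally bounded in $U$, uniformly in $M$, by the explicit blow-up solutions in
balls. So its limit solves the equation in $U$. Since
$\Psi_M(x)\ge MP_x\{W\text{ avoids }\overline U\}$, we have $\Psi_M\to\infty$
locally uniformly in $B\setminus\overline U$.

Let $w>0$ solve $\frac12\Delta w=w^{2p-1}$ in the unit ball, with nonzero
continuous boundary values supported in $\{y_1\ge\frac12\}$. For
$x\in\partial U$ and small $\delta$, rescale $w$ to $B(x,\delta)$, with the
first axis along the outer normal. Comparison gives
$\Psi_M(x)\ge\delta^{1-d/2}w(0)$ for large $M$, uniformly in $x$. Hence the
limit blows up at $\partial U$. There is only one such solution \cite{LN74}.
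\end{proof}

\begin{remark}[Comparison with other representations]
Superprocesses represent $\Delta u=u^\alpha$ for $1<\alpha\le2$, see
\cite{Dy02}; all our exponents are at least $3$. In the subcritical cases our
theorems are mean-field limits of a familiar type, compare \cite{MS82}, and the
gradient term in \eqref{rate} corresponds to the rate function found by Li and
Sznitman \cite{LS15} for random interlacements. In the critical cases the plain
mean-field answer, with $\beta$ in place of $\hb$, is wrong unless
$\beta\lambda\to0$. The closest rigorous analogues known to us concern
collisions at \emph{equal times}: annihilating Brownian spheres \cite{Sz87}, and
the dilute planar Bose gas \cite{LSY01}, whose coupling is also logarithmic.
\hfill$\Diamond$
\end{remark}

\begin{remark}[Comparison with work on the critical dimension]
Logarithmic intersection estimates for a fixed number of paths go back to
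Lawler, see \cite{La91}; see also \cite{Ai85}. The form $1/\beta+\lambda$ of the
effective coupling is the one predicted by renormalisation \cite{Du88}. In field
theory, a classical equation is expected to take over when the number of lines
is large on the scale set by the coupling \cite{BCMR19}.
Lemma~\ref{self} follows Lawler's idea that the potential of a path at one of
its own points is concentrated. For $d=4$ it is close to the law of large
numbers for the capacity of the Wiener sausage \cite{ASS19}.\hfill$\Diamond$
\end{remark}

\begin{remark}[What remains open]
We treat the repulsive sign only and obtain no rate of convergence. We do not
settle the uniqueness question in \cite{KM06} for the attractive eigenvalue
problem. Its unweighted version on planar convex domains was recently solved in
\cite{BCDT26,CLPZZ26}.\hfill$\Diamond$
\end{remark}

\section{Overview and setup of the proof}

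A new path sees the cloud as a random potential $Q$, concentrated near the
$(p-1)$-fold intersections. We show that the cloud is distributed according to
the linear Feynman--Kac weight of this potential. We then show that $Q$ acts like
a bounded potential, with $\beta$ replaced by $\hb$. Together these facts give a
closed equation.

\subsection{Notation and linear Feynman--Kac identities}
We may assume that $\beta<\infty$ and $\eps>0$. Indeed, fix $N$ and $x$. As
$\beta'\uparrow\infty$, respectively $\eps'\downarrow0$, the weights converge in
$L^1$ under $\E$ and $\E_x$, and their expectation under $\E$ is at least
$e^{-N\mu(B)}$. So the limiting cases follow by choosing $\beta'_N$ large enough,
respectively $\eps'_N$ small enough; this preserves \eqref{scaling}.

Put $k=p-1$ and write $\n^j$ for product measures. Constants $C,c>0$ do not
depend on $N$. We write $D[\delta]$ for the $\delta$-neighbourhood of $D$ and
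assume $U[4\eps]\subset K$. Let $\En(f,g)=\frac12\int\nabla f\cdot\nabla g$. If
$f$ is bounded with compact support in $B$, then $\A f\in\D(B)$ and
$\En(\A f,g)=\la f,g\ra$ for $g\in\D(B)$.

For bounded $V\ge0$ supported in $K$, let $\A_V$ be the Green operator of the
motion killed at rate $V$. It is symmetric, and the Markov property gives
\begin{equation}\label{res}
u_V=1-\A(Vu_V)=1-\A_VV,\qquad \A_Vf=\A f-\A(V\A_Vf).
\end{equation}
Since $\A\mu=1$ on $K$, it follows that
$\la\A_Vf,\mu\ra=\la\A\mu-1+u_V,f\ra$. Kac's moment formula therefore reads
\begin{equation}\label{Kac}
\n\Big[e^{-\la V,L\ra}\prod_{i=1}^j\la f_i,L\ra\Big]
=\sum_{\pi\in\mathfrak S_j}\Big\la\A\mu-1+u_V,\;
f_{\pi(1)}\A_V\big(f_{\pi(2)}\cdots\A_V(f_{\pi(j)}u_V)\big)\Big\ra .
\end{equation}
In particular, $e^{-\la V,L\ra}\n$ has mean occupation density $u_V^2$ on $K$.
Let $G_\eps$ be $G$ convolved with $\varphi_\eps$ in both variables. For
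$y,y'\in U$, by \eqref{Kac} and superharmonicity,
\begin{equation}\label{mom}
\n[L_\eps(y)]=1,\qquad \n[L_\eps(y)L_\eps(y')]=2G_\eps(y,y')\le2G(y,y').
\end{equation}

In the critical cases let $\Gamma$ be the free Green function, that is,
$\Gamma(y)=(2\pi^2|y|^2)^{-1}$ for $d=4$ and $\Gamma(y)=(2\pi|y|)^{-1}$ for
$d=3$. Then $\Gamma(y-y')-C\le G(y,y')\le\Gamma(y-y')$ on $K^2$, and
$G_\eps\le C\eps^{2-d}$. Furthermore
\begin{equation}\label{lam}
(d-2)k=2,\qquad 2^k\int_{\eps<|y|<1}\Gamma(y)^p\,dy=\lambda .
\end{equation}
In the subcritical cases $G^p$ is integrable on $U^2$. So in all cases
\begin{equation}\label{ints}
\iint_{U^2}G_\eps^{\,j}\le C\quad(j\le k),\qquad
2^k\iint_{U^2}G_\eps^{\,p}\le|U|\lambda+C .
\end{equation}
Finally, $\A^M$ is the operator with kernel $(G-M)_+$. The kernel $G\wedge M$ is
continuous, and $\delta_M:=\sup_x\A^M\1_K(x)\to0$ as $M\to\infty$.

\subsection{The potential created by the cloud}
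For a set $I$ of $k$ paths put
\[
m_I=\Big(\1_U\prod_{w\in I}L^w_\eps\Big)*\varphi_\eps ,
\]
so that $\ell_\eps(w,I)=\la m_I,L^w\ra$ and $\n^k[m_I]\le\1_K$. Define
\[
Q=\beta\sum_{I\subset\omega,\;|I|=k}m_I,\qquad
\theta_\omega(w)=e^{-\la Q,L^w\ra},\qquad u=u_Q .
\]
Adding a path $w$ to $\omega$ multiplies $e^{-\beta\cL}$ by $\theta_\omega(w)$.
Hence the ratio in \eqref{NFK} equals $\hE[u(x)]$.

Write $\sum^{\ne}$ for sums over ordered tuples of distinct paths of $\omega$.
The multivariate Mecke equation \cite[Ch.~4]{LP17} gives, for $H\ge0$,
\begin{equation}\label{Mecke}
\hE\sum\nolimits^{\ne}_{\mathbf w\in\omega^j}H(\mathbf w,\omega\setminus\mathbf w)
=N^j\,\hE\int H(\mathbf w,\omega)\,
e^{-\beta(\cL(\omega\cup\mathbf w)-\cL(\omega))}\,\n^j(d\mathbf w).
\end{equation}
Since $\cL$ is increasing, we obtain
\begin{equation}\label{dom}
\hE\sum\nolimits^{\ne}_{\mathbf w\in\omega^j}F(\mathbf w)\le N^j\,\n^j[F]
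\qquad\text{for }F\ge0 .
\end{equation}
This reduces all our error estimates to expectations for independent paths.

\begin{prop}[Self-consistency]\label{cons}
Fix $j\ge1$ and let $F_N$ be bounded in $L^2(\n^j)$. Then
\[
N^{-j}\sum\nolimits^{\ne}_{\mathbf w\in\omega^j}F_N(\mathbf w)
-\int F_N(\mathbf w)\prod_{i=1}^j\theta_\omega(w_i)\,\n^j(d\mathbf w)
\longrightarrow0\qquad\text{in }L^1(\hP).
\]
\end{prop}

Next put $b=\hb\lambda\in[0,1)$, and
\begin{equation}\label{defs}
\sigma=(1-b)Q=\hb\sum_Im_I,\qquad
V=\kappa_N\big(\1_U(u^2*\varphi_\eps)^k\big)*\varphi_\eps,\qquad
\zeta=\A(\sigma-V).
\end{equation}
Note that $0\le V\le\kappa_N$. The next result says that $\sigma$ looks like $V$
on large scales, but that on its own support its potential is higher by $b$.

\begin{prop}[Structure of the potential]\label{struct}
There are random bounded functions $\tau\ge0$ supported in $K$ such that, in
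$\hP$-probability,
\begin{enumerate}
\item[(a)] $\la f,\sigma-V\ra\to0$ for every $f\in C(K)$;
\item[(b)] $\la(\zeta-b)_+,\sigma\ra\to0$;
\item[(c)] $\int\tau\to0$ and $\sup_{\{\sigma>0\}}(b-\zeta-\A\tau)_+\to0$.
\end{enumerate}
\end{prop}

Both propositions are proved in Section~\ref{sec-cloud}. They are combined with
the following deterministic statement, proved in Section~\ref{sec-hom}.

\begin{prop}[Homogenisation]\label{hom}
Let $b_n\in[0,1)$, and let $Q_n,V_n,\tau_n$ be bounded nonnegative functions
supported in $K$, with $V_n\to V_\infty$ weakly$^*$ in $L^\infty$. Suppose that
{\rm(a)--(c)} hold for $\sigma_n=(1-b_n)Q_n$ and $\zeta_n=\A(\sigma_n-V_n)$.
Then
\[
u_{Q_n}\to u_{V_\infty}\text{ in }L^2_{\rm loc}(B),\qquad
Q_nu_{Q_n}\to V_\infty u_{V_\infty}\text{ weakly as measures.}
\]
Moreover $\A_{Q_n}f_n\to\A_{V_\infty}f$ in $L^2_{\rm loc}(B)$, whenever the
$f_n\ge0$ are uniformly bounded, are supported in a fixed compact subset of $B$,
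and converge to $f$ in $L^2$.
\end{prop}

We also need a bound on the strength of a single interaction, proved in
Section~\ref{sec-self}.

\begin{lemma}\label{inter}
There is $C$ such that for each $\delta>0$, uniformly in $x\in B$ and Borel sets
$D\subset B$,
\[
\int E_x\big[1\wedge\beta\la\1_Dm_I,L\ra\big]\,\n^k(dI)
\le C\hb\,\big(\A\1_{K\cap D[\delta]}(x)+o(1)\big).
\]
In particular $\n^p[1\wedge\beta\ell_\eps]\le C\hb$.
\end{lemma}

\subsection{Completion of the proofs}
Suppose that $\psi_1,\psi_2\ge0$ solve \eqref{eq}, and put
$f=\1_U(\psi_1^{2p-1}-\psi_2^{2p-1})$. Then
\[
0\le\la f,\psi_1-\psi_2\ra=-\kappa\la f,\A f\ra\le0,
\]
so $f=0$ and $\psi_1=\psi_2$. A solution satisfies the Euler--Lagrange equation
of the strictly convex functional in \eqref{rate}, so it is the unique
minimiser.

Take any sequence $N\to\infty$ and realise the tilted clouds on one probability
space. Along a subsequence, (a)--(c) hold almost surely; for (a), use a countable
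dense subset of $C(K)$ containing $1$. Fix such an outcome, and let $V_\infty$ be
a weak$^*$ limit point of $V$. By Proposition~\ref{hom}, $u\to u_{V_\infty}$ in
$L^2_{\rm loc}$ along the corresponding subsequence. Then \eqref{defs} yields
$V_\infty=\kappa\1_Uu_{V_\infty}^{2k}$. By \eqref{res}, $u_{V_\infty}$ solves
\eqref{eq}. Hence $\psi$ exists, and the only limit point is $V_\infty=V_*$. We
conclude that, in $\hP$-probability,
\begin{equation}\label{conv}
u\to\psi\text{ in }L^2_{\rm loc}(B),\qquad
Qu\to\kappa\1_U\psi^{2p-1}\text{ weakly.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{LLN}]
Work along a subsequence as above. Apply Proposition~\ref{hom} repeatedly in
\eqref{Kac}. This gives, almost surely,
\begin{equation}\label{weak}
\n[\theta_\omega F]\longrightarrow\n[e^{-\la V_*,L\ra}F]
\end{equation}
for every polynomial $F$ in the variables $\la f,L\ra$ with $0\le f\in C_c(B)$.
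Each of these variables has a finite exponential moment, by Kac's formula. So the
polynomials are dense among the $L$-measurable elements of $L^2(\n)$. Both
weights in \eqref{weak} are functions of $L$ bounded by one. Hence \eqref{weak}
extends to all $F\in L^2(\n)$, and it holds in probability along the full
sequence. Now use Proposition~\ref{cons} with $j=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $x\in B$ and $\delta>0$, and let $D=B\cap B(x,\delta)$. We have
\[
1-u(x)=\int(G(x,y)\wedge M)\,Q(y)u(y)\,dy+\A^M(Qu)(x).
\]
The limit of the first term is given by \eqref{conv}. For large $M$ the function
$(G(x,\cdot)-M)_+$ vanishes outside $D$. As $u\le u_{\1_DQ}$, we then get
\[
0\le\A^M(Qu)(x)\le\A(\1_DQu_{\1_DQ})(x)=1-u_{\1_DQ}(x)
\le\sum_IE_x\big[1\wedge\beta\la\1_Dm_I,L\ra\big].
\]
By \eqref{dom}, Lemma~\ref{inter} and \eqref{scaling}, the expectation of the
last sum is at most $C\A\1_{K\cap B(x,2\delta)}(x)+o(1)$. Let $N\to\infty$, then
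$M\to\infty$, then $\delta\to0$. It follows that $u(x)\to\psi(x)$ in
probability. Since $0\le u\le1$, this proves \eqref{NFK}.

For \eqref{rate}, let $Z(t)$ be the expectation of $e^{-\beta\cL}$ at intensity
$tN\n$, with the same $\beta$ and $\eps$. Let $\hE_t$ be the tilted expectation.
Differentiating the Poisson series gives
\[
-\frac1N\frac{d}{dt}\log Z(t)=\hE_t\,\n[1-\theta_\omega],\qquad
\n[1-\theta_\omega]=\la\A(Qu),\mu\ra=\int Qu\;\in[0,\mu(B)].
\]
For $t\in(0,1]$, condition \eqref{scaling} holds with $\kappa_t=\kappa t^k$. Let
$\psi_t$ be the corresponding solution. By \eqref{conv} and bounded convergence,
\begin{equation}\label{thermo}
-\frac1N\log Z(1)\longrightarrow\int_0^1\kappa_t\int_U\psi_t^{2p-1}\,dy\,dt .
\end{equation}
Let $\Phi(t)=\min_v\{\frac t2\|\nabla v\|_2^2+\frac{\kappa t^p}{p}\int_Uv^{2p}\}$.
The minimum is attained at $\psi_t$. Testing \eqref{eq} with $1-\psi_t$ gives
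\[
\tfrac12\|\nabla\psi_t\|_2^2=\kappa_t\int_U(1-\psi_t)\psi_t^{2p-1}\le\kappa|U|.
\]
Hence $\Phi$ is Lipschitz on $[0,1]$ with $\Phi(0)=0$. Wherever it is
differentiable,
\[
\Phi'(t)=\tfrac12\|\nabla\psi_t\|_2^2+\kappa_t\int_U\psi_t^{2p}
=\kappa_t\int_U\psi_t^{2p-1}.
\]
So the limit in \eqref{thermo} is $\Phi(1)$.
\end{proof}

\section{The potential of an intersection measure on its support}\label{sec-self}

In the critical cases, the intersection of $k$ paths has dimension $d-2$. Every
scale then contributes the same amount, on average, to the potential at one of
its points. We show that the sum over scales is rarely much below its mean
$\lambda$.

\begin{lemma}\label{self}
In the critical cases there are numbers $r,\eta\to0$ with $r\ge\eps$, and sets
$Z_I\subset K$ depending measurably on the $k$ paths $I$, with the following
properties.
\begin{enumerate}
\item[(i)] If $m_I(x)>0$, then $B(x,\eps)\subset Z_I$ or
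\[
\int_{B(x,2r)}G(x,y)\,m_I(y)\,dy\ge(1-\eta)\lambda .
\]
\item[(ii)] The function $\chi_\eps(y)=\eps^{-2}\,\n^k\{I:y\in Z_I\}$ satisfies
$\lambda\|\chi_\eps\|_{L^d}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\log(1/\eps)$, $a=t^{1/4}$, $s=t^{1/2}$ and $r=e^{-a}$. Call
$z\in\eps\mathbb Z^d\cap U[2\eps]$ \emph{visited} if every path of $I$ hits the
closed ball $\overline B(z,3\eps)$. For the next three steps fix $z$ with
$B(z,r)\subset U$, and take it as the origin. Define the shells
\[
D_j=\{\rho_j<|y|<R_j\},\qquad
\rho_j=3\eps\,e^{a+(j-1)(s+a)},\quad R_j=\rho_je^s,\qquad j=1,\dots,J,
\]
where $J$ is maximal with $R_J\le r$. Then $J\sim t/s$. We study
\[
Y(z)=\sum_{j=1}^J\int_{D_j}\Gamma(y)\prod_{w\in I}L_\eps^w(y)\,dy .
\]

\emph{Step 1: independent pieces.} Extend the paths to unkilled Brownian motions.
Their starting points are at distance at least $c$ from $U$. So the event that
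all of them hit $\overline B(0,3\eps)$ has $\n^k$-measure at most
$C\eps^{(d-2)k}=C\eps^2$. Condition on this event and on the starting points. Up
to the hitting time each path is the Doob transform of Brownian motion by
$\Gamma$, and afterwards it is a Brownian motion.

From each path we take two pieces for every $j$. The \emph{inward} piece runs
from the first visit to $\{|y|=R_j\}$ to the first visit to $\{|y|=\rho_j\}$. The
\emph{outward} piece starts at the first visit to $\{|y|=\rho_j\}$ after hitting
$\overline B(0,3\eps)$, and ends at the next visit to $\{|y|=R_j\}$. Let $Y_j$ be
the $j$th term of $Y(z)$, with each $L^w$ replaced by the sum of the occupation
measures of its two $j$th pieces. If $z$ is visited, all pieces are completed
before the paths leave $B$, and so $Y(z)\ge\sum_jY_j$.

Before each piece, and after the preceding one, the path crosses a shell whose
radii have ratio at least $ce^a$. By the formula for the interior and exterior
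Poisson kernel of a ball, the starting point of the piece, given the preceding
pieces, has density at most $1+Ce^{-a}$ with respect to the uniform law on its
sphere. For small $\eps$ we have $(1+Ce^{-a})^{2kJ}\le2$. So the joint law of the
pieces is at most twice the law $\mathsf P$ under which they are independent with
uniform starting points. Under $\mathsf P$ the $Y_j$ are independent.

\emph{Step 2: two moments.} Under $\mathsf P$, the mean occupation densities in
$D_j$ of an outward and an inward piece are, respectively,
\[
\Gamma(y)\big(1-(|y|/R_j)^{d-2}\big)\qquad\text{and}\qquad
\Gamma(y)\big(1-(\rho_j/|y|)^{d-2}\big).
\]
After convolution with $\varphi_\eps$, both are $(1+o(1))\Gamma(y)$, uniformly
for $\rho_je^a<|y|<R_je^{-a}$. By \eqref{lam},
\begin{equation}\label{mean}
\sum_{j=1}^J\mathsf E\,Y_j\ge(1-o(1))\,J(s-2a)\frac\lambda t=(1-o(1))\lambda .
\end{equation}
Every piece has mean occupation density at most $\Gamma$ everywhere. Its Green
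function is at most $\Gamma(y-y')$ for an outward piece, and at most
$\Gamma(y-y')\Gamma(y')/\Gamma(y)$ for an inward piece. In both cases the second
moment density is at most $(\Gamma(y)+\Gamma(y'))\Gamma(y-y')$. On $D_j^2$ this
bound survives convolution with $\varphi_\eps$, up to a constant. For
$|y|\le|y'|$ we also have $\Gamma(y')\le C\Gamma(y-y')$, which bounds the cross
terms between the two pieces of a path. Therefore
\begin{equation}\label{var}
\mathsf E\,Y_j^2\le C\int_{D_j}\Gamma(y)^p
\int_{|y|\le|y'|\le R_j}\frac{dy'}{|y'|^{d-2}\,|y-y'|^{2}}\;dy\le Cs^2 .
\end{equation}

\emph{Step 3: the lower tail.} For independent nonnegative variables, the
inequality $e^{-x}\le1-x+x^2/2$, $x\ge0$, and Chernoff's bound give
\[
\mathsf P\Big\{\sum_j(Y_j-\mathsf EY_j)\le-\xi\Big\}
\le\exp\Big(-\frac{\xi^2}{2\sum_j\mathsf EY_j^2}\Big).
\]
Take $\xi=t^{7/8}$. By \eqref{var}, $\sum_j\mathsf EY_j^2\le Ct^{3/2}$. With
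\eqref{mean} and Step 1 we find $\eta'\to0$, independent of $z$, such that
\begin{equation}\label{bad}
\n^k\{z\text{ is visited and }Y(z)<(1-\eta')\lambda\}\le C\eps^2e^{-ca}.
\end{equation}

\emph{Step 4: conclusion.} Call a visited point $z$ \emph{good} if
$B(z,r)\subset U$ and $Y(z)\ge(1-\eta')\lambda$. Let $Z_I$ be the union of the
balls $B(z,2\eps)$ over the visited points that are not good. By \eqref{bad} and
the hitting estimate in Step 1,
\[
\chi_\eps\le Ce^{-ca}\1_K+C\1_{(\partial U)[2r]} .
\]
As $\partial U$ is Lipschitz, the last set has volume at most $Ce^{-a}$. Since
$\lambda\le Ca^4$, (ii) follows.

Suppose $m_I(x)>0$. Then $x\in U[\eps]$ and all paths enter $B(x,2\eps)$. As
$d\le4$, there is a lattice point $z$ with $|x-z|\le\eps$, and it is visited. If
$z$ is not good, then $B(x,\eps)\subset Z_I$. If $z$ is good, let $y$ lie in one
of its shells and $|y'-y|<\eps$. Then $|x-y'|\le(1+e^{-a})|y-z|<2r$, so
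$G(x,y')\ge(1-o(1))\Gamma(y-z)$ uniformly. Hence the integral in (i) is at least
$(1-o(1))Y(z)$.
\end{proof}

Since $\int_{B(x,\eps)}G(x,y)\,dy\ge c\eps^2$, we can choose $C_1$ such that
$\tau_I=C_1\eps^{-2}\1_{Z_I}$ satisfies
\begin{equation}\label{cover}
\int_{B(x,2r)}G(x,y)\Big(\frac{m_I(y)}\lambda+\tau_I(y)\Big)dy\ge1-\eta
\qquad\text{whenever }m_I(x)>0 .
\end{equation}
By (ii) and H\"older's inequality,
\begin{equation}\label{small}
\lambda\,\n^k\Big[\int\tau_I\Big]\to0,\qquad
\lambda\,\sup_x\n^k[\A\tau_I(x)]\to0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{inter}]
Since $\n^k[m_I]\le\1_K$, the left side is at most $\beta\A\1_{K\cap D}(x)$. This
settles the subcritical cases. In the critical cases, let $2r<\delta$ and
$\eta\le\frac12$. By \eqref{cover}, the potential
$h=\A(\1_{D[\delta]}(m_I/\lambda+\tau_I))$ is at least $\frac12$ on
$D\cap\{m_I>0\}$. The maximal inequality for the nonnegative supermartingale
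$h(W_t)\1_{\{t<T\}}$ shows that
\[
P_x\{\la\1_Dm_I,L\ra>0\}\le2h(x).
\]
By \eqref{small}, the left side in the lemma is thus also at most
$2\lambda^{-1}(\A\1_{K\cap D[\delta]}(x)+o(1))$. Now use
$\min\{\beta,1/\lambda\}\le2\hb$. For the last claim take $D=B$ and integrate
against $\mu$.
\end{proof}

\section{Analysis of the tilted cloud}\label{sec-cloud}

\subsection{Proof of Proposition~\ref{cons}}
We compare an empirical average with the average of its conditional
expectations. This is a known route to mean-field equations, see for instance
\cite{Ch07}.

By \eqref{dom} and $\theta_\omega\le1$, truncating $F_N$ at levels $\pm M$ changes
both terms by at most $C/M$ in $L^1(\hP)$. So assume $|F_N|\le1$. Call the two
terms $S(\omega)$ and $R(\omega)$. We show that $\hE(S-R)^2=O(1/N)$.

For $j$-tuples $\mathbf w,\mathbf w'$ of additional paths, let
$X(\mathbf w,\mathbf w',\omega)$ be the sum of $\ell_\eps$ over those
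$p$-subsets of $\omega\cup\mathbf w\cup\mathbf w'$ which contain at least two
additional paths. In $\hE S^2$, pairs of tuples with a common path contribute
$O(1/N)$, by \eqref{dom}. Apply \eqref{Mecke} to the remaining pairs and to
$\hE[SR]$. Up to this error, each of $\hE S^2$, $\hE[SR]$ and $\hE R^2$ has the
form
\[
\hE\int F_N(\mathbf w)F_N(\mathbf w')
\prod_{i=1}^j\theta_\omega(w_i)\theta_\omega(w_i')\;e^{-\beta X'}\,
\n^{2j}(d\mathbf w\,d\mathbf w'),\qquad 0\le X'\le X .
\]
Indeed, $X'=X$ for $S^2$ and $X'=0$ for $R^2$. For $SR$, the sum $X'$ consists of
those terms of $X$ which involve at most one path of $\mathbf w'$. Now
$1-e^{-\beta X}$ is at most the sum of $1\wedge\beta\ell_\eps$ over the terms of
$X$. By \eqref{dom} and Lemma~\ref{inter}, the three expressions differ by at
most
\[
C\sum_{i=2}^pN^{p-i}\,\n^p[1\wedge\beta\ell_\eps]\le CN^{p-2}\hb=O(1/N).
\]
This completes the proof.\qed

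\subsection{Proof of Proposition~\ref{struct}}
(a) Apply Proposition~\ref{cons} with $j=k$ and $F_N(I)=\la f,m_I\ra$. These
functions are bounded in $L^2(\n^k)$ by \eqref{mom} and \eqref{ints}. By
\eqref{Kac}, $\n[\theta_\omega L_\eps(y)]=u^2*\varphi_\eps(y)$ for $y\in U$.
After multiplication by $\kappa_N$, the two terms in that proposition are
therefore $\la f,\sigma\ra$ and $\la f,V\ra$. This proves (a).

In particular $\int\sigma\le C$ with probability tending to one. The functions
$G(x,\cdot)\wedge M$, $x\in K$, form a compact subset of $C(K)$. Hence, for
fixed $M$,
\begin{equation}\label{near}
\sup_K|\zeta-\A^M\sigma|\le C\delta_M+o(1)\qquad\text{in probability.}
\end{equation}

(c) In the subcritical cases $b=0$. We take $\tau=0$ and let $M\to\infty$ in
\eqref{near}. In the critical cases take $\tau=b\sum_I\tau_I$. By \eqref{dom} and
\eqref{small},
\[
\hE\int\tau\le\kappa_N\,\lambda\,\n^k\Big[\int\tau_I\Big]\longrightarrow0 .
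\]
If $\sigma(x)>0$, then $m_I(x)>0$ for some $I$, and
$\sigma+\tau\ge b(m_I/\lambda+\tau_I)$. For fixed $M$ we have
$(G(x,\cdot)-M)_+\ge(1-o(1))G(x,\cdot)$ on $B(x,2r)$, because $r\to0$. So
\eqref{cover} gives $\A^M\sigma(x)+\A\tau(x)\ge b-o(1)$, uniformly in such $x$.
Now use \eqref{near} and let $M\to\infty$.

(b) By \eqref{near} it suffices to show that
$\hE\la(\A^M\sigma-b)_+,\sigma\ra\le C\delta_M+o(1)$. Since $b=\hb\lambda$,
\begin{equation}\label{split}
\la(\A^M\sigma-b)_+,\sigma\ra\le
\hb^2\sum_I\la(\A m_I-\lambda)_+,m_I\ra+\hb^2\sum_{I\ne I'}\la\A^Mm_{I'},m_I\ra .
\end{equation}
We use \eqref{dom}, \eqref{mom} and $\hb N^k\le C$. In the second sum, disjoint
pairs $I,I'$ contribute at most $C\delta_M$ in expectation. Pairs with exactly
$j$ common paths, $1\le j\le k-1$, contribute at most
\[
C\hb^2N^{2k-j}\iint_{U^2}G_\eps\,(2G_\eps)^j=O(1/N),
\]
by \eqref{ints}. The first sum has expectation at most
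$C\hb\,\n^k\la(\A m_I-\lambda)_+,m_I\ra$. By \eqref{ints} again,
\begin{equation}\label{signed}
\n^k\la\A m_I-\lambda,m_I\ra=2^k\iint_{U^2}G_\eps^{\,p}-\lambda|U|\le C .
\end{equation}
As $\hb\to0$, this finishes the subcritical cases.

In the critical cases we must also bound the negative part. By
Lemma~\ref{self}(i), $(\lambda-\A m_I)_+\le\lambda(\eta+\1_{Z_I})$ on
$\{m_I>0\}$. Moreover $\n^k[m_I(x)^2]\le(2\sup G_\eps)^k\le C\eps^{-2}$. The
Cauchy--Schwarz inequality and Lemma~\ref{self}(ii) give
\[
\n^k\la(\lambda-\A m_I)_+,m_I\ra
\le\lambda\Big(\eta|U|+C\int_K\chi_\eps^{1/2}\Big)=o(\lambda).
\]
Add this to \eqref{signed}. The first sum in \eqref{split} then has expectation
at most $C\hb(1+o(\lambda))$. This tends to zero because $\hb\lambda\le1$.\qed

\section{Identification of the effective potential}\label{sec-hom}

We prove Proposition~\ref{hom} by the method of oscillating test functions of
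Cioranescu and Murat \cite{CM82}, with $\zeta_n$ as the test function. We treat
its assertions together. Let $\gamma\in\{0,1\}$ and put
\[
v_n=\gamma u_{Q_n}+\A_{Q_n}f_n,\qquad e_n=Q_nv_n .
\]
By \eqref{res}, $v_n=\gamma+\A(f_n-e_n)$.

\emph{Step 1: compactness.} Since $v_n\ge0$, we have $0\le\A e_n\le C$. Hence
$\int e_n=\la\A e_n,\mu\ra\le C$ and $\En(\A e_n,\A e_n)\le C$. Thus $v_n$ is
bounded in $L^\infty$ and in $H^1_{\rm loc}$. Along a subsequence, $v_n\to v$ in
$L^2_{\rm loc}$, and $e_n$ converges weakly to a measure $e$ on $K$.

Since $\zeta_n\ge-\A V_n\ge-C$, conditions (a) and (b) give
\[
\En(\zeta_n,\zeta_n)=\la\zeta_n,\sigma_n-V_n\ra
\le\la(\zeta_n-b_n)_+,\sigma_n\ra+\int\sigma_n+C\le C .
\]
By (a), $\zeta_n\to0$ as distributions. Therefore $\nabla\zeta_n\to0$ weakly in
$L^2$, and $\zeta_n\to0$ in $L^2_{\rm loc}$.

\emph{Step 2: the value of $\zeta_n$ where the killing occurs.} We claim that
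\begin{equation}\label{key}
\la|\zeta_n-b_n|,e_n\ra\longrightarrow0 .
\end{equation}
The function $e_n$ vanishes outside $\{\sigma_n>0\}$. So (c) and Step 1 give
\[
\la(b_n-\zeta_n)_+,e_n\ra\le o(1)\int e_n+\la\tau_n,\A e_n\ra\longrightarrow0 .
\]
The function $g_n=(\zeta_n-b_n)_+$ lies in $\D(B)$, and by (b),
\[
\En(g_n,g_n)=\En(g_n,\zeta_n)=\la g_n,\sigma_n-V_n\ra
\le\la g_n,\sigma_n\ra\longrightarrow0 .
\]
Hence $\la g_n,e_n\ra=\En(g_n,\A e_n)\to0$, and \eqref{key} follows.

\emph{Step 3: passage to the limit.} For $\phi\in C_c^\infty(B)$, Step 1 shows
that
\[
\En(\phi v_n,\zeta_n)-\En(v_n,\phi\zeta_n)
=\frac12\int\nabla\phi\cdot(v_n\nabla\zeta_n-\zeta_n\nabla v_n)\longrightarrow0 .
\]
Using $v_n\sigma_n=(1-b_n)e_n$, we can write the left side as
\[
\la\phi v_n,\sigma_n-V_n\ra-\la\phi\zeta_n,f_n-e_n\ra
=\big\la\phi,\;e_n+(\zeta_n-b_n)e_n-v_nV_n-\zeta_nf_n\big\ra .
\]
By \eqref{key} and Step 1, this converges to $\la\phi,e-vV_\infty\ra$. Thus
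$e=V_\infty v$, and $v=\gamma+\A(f-V_\infty v)$.

This equation has only one bounded solution. Indeed, the difference $w$ of two
solutions satisfies $w=-\A(V_\infty w)$. So
$\la V_\infty w,w\ra=-\la V_\infty w,\A(V_\infty w)\ra\le0$, which forces
$V_\infty w=0$ and $w=0$. By \eqref{res},
$v=\gamma u_{V_\infty}+\A_{V_\infty}f$. The limit does not depend on the
subsequence, and Proposition~\ref{hom} is proved.\qed

\end{document}
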